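\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\HS}{\mathbb H^{d+1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}

\title[Entropy rigidity of frame flows]{Entropy rigidity of frame flows and spherical slices of limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every ergodic invariant probability measure of the frame flow on an arbitrary hyperbolic manifold, we compute the dimension of its leafwise measures along \emph{every} connected subgroup of the horospherical group. The only source of a non-generic value is a single totally geodesic submanifold carrying the measure. We deduce the optimal bound, valid for all round spheres, for the dimension of spherical slices of geometrically finite limit sets. For convex cocompact groups, this gives the optimal non-concentration exponent of the Patterson--Sullivan measure and, in dimension at least four, an explicit rate of decay of matrix coefficients of the frame flow modulo finitely many irreducible representations. No Diophantine or arithmetic hypothesis is used.
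\end{abstract}

\maketitle

\section{Introduction}

Let $G=\SO(d+1,1)^\circ$, acting on $\HS$ and on $\partial\HS=\R^d\cup\{\infty\}\cong\mathbb S^d$. Let $\Gamma<G$ be a discrete subgroup with limit set $\Lambda$ and critical exponent $\delta$. The frame flow is the right action of $A=\{a_t\}$ on $\Gamma\backslash G$, and its unstable horospherical subgroup is the translation group $\{n_z:z\in\R^d\}$.

Li--Pan--Sarkar \cite{LPS}, following Sarkar--Winter \cite{SW}, proved that the frame flow is exponentially mixing for the Bowen--Margulis--Sullivan measure when $\Gamma$ is Zariski dense and geometrically finite. Their geometric input is the \emph{non-concentration property}: $\Lambda$ does not lie close to a proper subsphere at small scales. This property is qualitative, and the resulting rate of mixing is unspecified. In this paper we determine exactly how much a limit set can concentrate along a sphere. The answer comes from a rigidity theorem which applies to all discrete subgroups and all ergodic invariant measures.

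For a subspace $U\subset\R^d$ and an $A$-invariant ergodic probability measure $\mu$, let $\dim_U\mu$ be the dimension of the leafwise measures of $\mu$ along $\{n_u:u\in U\}$. This is the contribution of $U$ to the entropy of $\mu$. Let $G_U$ be the stabilizer of $U\cup\{\infty\}$. A \emph{sphere} is a round sphere $\Sigma\subset\mathbb S^d$ with $0\le\dim\Sigma\le d$, and $\delta_\Sigma$ denotes the critical exponent of $\operatorname{Stab}_\Gamma(\Sigma)$.

\begin{theorem}\label{thm:main}
Let $\Gamma<G$ be any discrete subgroup and $\mu$ an $A$-invariant ergodic probability measure on $\Gamma\backslash G$ with entropy $h>0$. There exist a subspace $W\subset\R^d$ and $g\in G$ such that:
\begin{enumerate}
\item $\mu(\Gamma\backslash\Gamma gG_W)=1$, and $h\le\delta_\Sigma$ for $\Sigma=g(W\cup\{\infty\})$;
\item for every subspace $U\subset\R^d$, we have
\[
\dim_U\mu=\max\{0,\ h-\dim(W/(U\cap W))\}.
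\]
\end{enumerate}
\end{theorem}

Thus $\dim_U\mu=\max\{0,h-\operatorname{codim}U\}$ for all $U$, unless $\mu$ is carried by one proper immersed totally geodesic submanifold. The orbit in (1) is not asserted to be closed.

For $1\le k\le d-1$, define
\[
\alpha_k=\sup_\Sigma\bigl(\delta_\Sigma-\max\{0,\dim\Sigma-k\}\bigr)\ge0,
\]
the supremum being over all spheres. The term $\Sigma=\mathbb S^d$ is $\delta-(d-k)$, the value predicted by the Marstrand--Mattila theorem for a random slice.

\begin{theorem}\label{thm:slices}
Let $\Gamma<G$ be non-elementary and geometrically finite, $1\le k\le d-1$, and $\epsilon>0$. For every $k$-sphere $C$ and $r\in(0,1)$, the part of $\Lambda$ within distance $r$ of $C$ is covered by $O_{\Gamma,\epsilon}(r^{-\alpha_k-\epsilon})$ balls of radius $r$. The exponent $\alpha_k$ is optimal. If $\Gamma$ is convex cocompact, then moreover $\sup_C\dim_{\mathrm H}(\Lambda\cap C)=\alpha_k$.
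\end{theorem}

The next corollary uses the Ahlfors regularity of the Patterson--Sullivan measure $\mu^{\mathrm{PS}}$ \cite{Sul}, and the fact that an element of $\PSL_2(\C)$ preserving a circle has real squared trace.

\begin{corollary}
Let $\Gamma$ be non-elementary and convex cocompact.
\begin{enumerate}
\item The $r$-neighborhood of any $k$-sphere has $\mu^{\mathrm{PS}}$-measure $O_{\Gamma,\epsilon}(r^{\delta-\alpha_k-\epsilon})$, and this exponent is optimal.
\item If $d=2$ and $\operatorname{tr}(\gamma)^2\notin\R$ for all nontrivial $\gamma\in\Gamma$, then every circle meets $\Lambda$ in a set of upper box dimension at most $\max\{0,\delta-1\}$.
\end{enumerate}
\end{corollary}

Finally, slices of codimension two control the rate of mixing.

\begin{theorem}\label{thm:gap}
Let $d\ge3$ and let $\Gamma<G$ be non-elementary, torsion-free, and convex cocompact of infinite covolume. Set $s_*=\max\{d/2,\ d-2,\ 1+\alpha_{d-2}\}$. For all $\epsilon>0$, there is a $G$-invariant orthogonal decomposition $L^2(\Gamma\backslash G)=\mathcal H_{\mathrm{fin}}\oplus\mathcal H_0$, where $\mathcal H_{\mathrm{fin}}$ is a finite sum of irreducible representations, and a Sobolev norm $\mathcal S$ such that
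\[
|\langle a_t\phi,\psi\rangle|\ll e^{-(d-s_*-\epsilon)t}\mathcal S(\phi)\mathcal S(\psi)\qquad\text{for all smooth $\phi,\psi\in\mathcal H_0$ and $t>0$}.
\]
\end{theorem}

If no non-elementary subgroup of $\Gamma$ preserves a proper sphere, then $s_*=\max\{d/2,d-2,\delta-1\}$. The classification of the unitary dual alone gives $d-1$ in place of $s_*$; see Mohammadi--Oh \cite{MO2}. Kelmer--Khalil--Sarkar \cite{KKS} recently established a strong spectral gap for geometrically finite groups. The point of Theorem~\ref{thm:gap} is its explicit size.

\subsection{Connections, applications, and further directions}
For the Bowen--Margulis--Sullivan measure, the threshold $\delta=\operatorname{codim}U$ was discovered by Mohammadi--Oh \cite{MO1} and studied further by Maucourant--Schapira \cite{MS} and Dufloux \cite{Duf}. That measure is invariant under rotations of the frame, so projection theorems for almost every direction suffice. A general invariant measure has no such symmetry. For ergodic CP-distributions in the plane, Wu \cite{Wu2} showed that there are at most countably many exceptional directions. Theorem~\ref{thm:main} identifies all exceptional directions for frame flows, in all dimensions. For $d=2$, Solan \cite{Sol} proved a rigidity theorem for measures whose dimension along a line is close to $1$; here any positive dimension suffices.

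Theorem~\ref{thm:slices} is a Kleinian counterpart of Furstenberg's slicing conjecture, proved by Shmerkin \cite{Shm} and Wu \cite{Wu1}. Spheres contained in $\Lambda$ were classified by Lee--Oh \cite{LO}. For manifolds with totally geodesic core boundary and large $\delta$, Oh \cite{Oh} proved that the dimensions of slices by separating spheres with closed orbits converge to the generic value. Our result is complementary: it concerns all spheres and all $\delta$, but it computes only the largest slice. When one sphere has a large stabilizer, we do not obtain a better bound for the remaining spheres. We also do not know whether $s_*$ is optimal.

\subsection{Outline of the proof}
We magnify unstable leaves through a random dyadic grid, as in Furstenberg's CP-chains \cite{Fur}. Let $W$ be a smallest subspace carrying all the entropy. The past and the future of a geodesic are asymptotically independent (cf.\ \cite{BPS}). This forces the sphere tangent to $W$ to have a zero-dimensional distribution. We show that a non-atomic zero-dimensional measure carries an equivariant family of tangent directions, which is incompatible with recurrence along two opposite unipotent groups. This proves (1), and replaces the Diophantine condition one would expect to need.

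For (2), suppose that $\dim_U\mu>0$. Then a thin tube along $U$ contains exponentially many magnified copies of essentially the same measure. They differ by M\"obius maps with distinct poles, yet they have the same projection modulo $U$. Hence that projection is almost invariant under a translation, and so has full dimension in some direction. The principle that overlaps force saturation is due to Hochman \cite{Hoc}; it is combined with linearization in \cite{BHR} and extended to ergodic measures in \cite{JR}. We use Pinsker's inequality in place of Hochman's inverse theorem, together with the local entropy averages of Hochman--Shmerkin \cite{HS}.

\subsection{Organization of the paper}
Sections~\ref{sec:prelim} and~\ref{sec:mag} set up the magnification process. Theorem~\ref{thm:main} is proved in Sections~\ref{sec:carrier} and~\ref{sec:sat}, Theorem~\ref{thm:slices} in Section~\ref{sec:slices}, and Theorem~\ref{thm:gap} in Section~\ref{sec:gap}.

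\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic spaces}
We use the upper half space model with $o=(0,1)$. On the boundary, $n_z(p)=p+z$ and $a_t(p)=e^{-t}p$. Put $a=a_{\ln2}$, so that $n_za=an_{2z}$ and $n_za^no=(z,2^{-n})$. The endpoints of a frame $g$ are $g^+=g(0)$ and $g^-=g(\infty)$. The stable horospherical subgroup consists of the elements $\bar n_z=\iota n_z\iota$, where $\iota(p)=p/|p|^2$. A point at distance $t$ from $o$, known up to bounded error, determines the endpoint of the ray from $o$ through it up to $O(e^{-t})$, and conversely.

\subsection{Entropy}
We write $\log=\log_2$. Shannon entropy and mutual information are denoted by $H$ and $I$. For a vector $X$, put $[X]_n=\lfloor2^nX\rfloor$ coordinatewise. For a measure $\lambda$, put $H_n(\lambda)=H([X]_n)$ with $X\sim\lambda$. Points of a manifold are discretized through a fixed smooth embedding into a Euclidean space. We use three standard facts.
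\begin{enumerate}
\item[(E1)] Suppose that $X_n$ takes $2^{O(n)}$ values given $\cC_n$. If, for all $\epsilon>0$, off an event of probability $\epsilon$, $\cC_n$ confines $X_n$ to $O_\epsilon(1)$ values, then $H(X_n|\cC_n)=o(n)$. The event will be that finitely many random elements, with laws independent of $n$, leave a compact set.
\item[(E2)] (Pinsker) If $I(X;Y|\cC)\to0$, then the expected total variation distance between the laws of $X$ given $(\cC,Y)$ and given $\cC$ tends to $0$.
\item[(E3)] For increasing $\sigma$-algebras $\cC_j\subset\cC$, we have $\sum_{j\ge0}I(X;\cC_{j+q}|\cC_j)\le qI(X;\cC|\cC_0)$.
\end{enumerate}

\subsection{Leafwise dimension}\label{subsec:leaf}
Let $E\subset\R^d$ be a subspace with an orthonormal basis and unit cube $Q_E$. Given a probability measure $\mu$ on $\Gamma\backslash G$, let $x\sim\mu$ and let $z$ be uniform in $Q_E$, independent of $x$. Define
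\begin{gather*}
y=xn_{-z},\qquad z_n=2^nz-[z]_n,\qquad y_n=xa^nn_{-z_n}=yn_{2^{-n}[z]_n}a^n,\\
\cF_n=\sigma(y,[z]_n)=\sigma(y_n,[z]_n),\qquad F_n^E(\mu)=H([z]_n|y).
\end{gather*}
Since $[z]_n$ is independent of $(y_n,z_n)$, the law $\nu_n$ of $z_n$ given $\cF_n$ depends only on $y_n$. Hence
\begin{equation}\label{eq:chain}
F^E_{n+q}(\mu)=F^E_n(\mu)+F^E_q(\mu a^n).
\end{equation}
Being a conditional entropy of a finite-valued variable, $F^E_n$ is concave and weakly upper semicontinuous. On a convex combination of two measures, it exceeds the corresponding average by at most $1$.

If $\mu$ is $a$-invariant, then $F^E_n=nF^E_1$. The ergodic component of $x$ is a function of $y$, because $x$ and $y$ have the same backward Birkhoff averages. So $F_1^E(\mu)$ is the average of its values on the ergodic components.

Let $\mu$ be $a$-invariant and ergodic. Then $(y_n,z_n)$ is a stationary ergodic process, since the doubling map is mixing. The measure $\nu=\nu_0$ is the normalized restriction to $Q_E$ of a translate of the leafwise measure at $x$, and $F_1^E(\mu)=\dim_E\mu$. We use the following theorem \cite[Theorem 7.6]{EL}: the contribution of the full unstable, or stable, horospherical subgroup equals the entropy. That is, $\dim_{\R^d}\mu=h$, where $h$ is the entropy of $a$ in base $2$.

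The $a$-ergodic components of an $A$-ergodic measure are $A$-translates of each other, and share its entropy and leafwise dimensions. It therefore suffices to prove Theorem~\ref{thm:main} for $a$-invariant ergodic measures. In Sections~\ref{sec:mag}--\ref{sec:sat}, $\mu$ is such a measure with $h>0$.

\section{The magnification process}\label{sec:mag}

\subsection{Dimension conservation}
For $U\subset E$, let $\pi_U$ be the orthogonal projection of $E$ with kernel $U$, and put $B_n(U)=H([\pi_Uz]_n|y)$. The following is a form of Furstenberg's dimension conservation \cite{Fur}.

\begin{lemma}\label{lem:cons}
We have $B_n(U)/n\to\dim_E\mu-\dim_U\mu$. If $U$ is spanned by basis vectors, then $B_n(U)-B_{n-1}(U)$ increases to this limit.
\end{lemma}

\begin{proof}
Suppose first that $U$ is spanned by basis vectors. Split the $l$-th binary digit of $z$ as $(u_l,v_l)$ along $U$ and its complement. By the chain rule and stationarity,
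\[
n\dim_E\mu=B_n(U)+\sum_{l=1}^nH(u_1|y,v_1,\dots,v_l).
\]
The summands decrease to $H(u_1|y,\pi_Uz)$. This equals $F_1^U(\mu)$, since $\pi_Uz$ is independent of $x$ and of the $U$-component of $z$.

In general, let $z'$ be uniform in a unit cube adapted to $U$, independent of $(x,z)$. Put $y'=xn_{-z'}$ and $u=z-z'$. Then $\sigma(y,u)=\sigma(y',u)$. Moreover $I(z;u|y)\le I(x,z;u)=I(z;u)=O(1)$, and likewise for $z'$. Conditioning on $u$ gives $B_n(U)=H([\pi_Uz']_n|y')+O(1)$.
\end{proof}

Fix a subspace $W$ of minimal dimension with $\dim_W\mu=h$, and put $m=\dim W\ge1$. Apply Lemma~\ref{lem:cons} with $E=\R^d$. Since $\pi_{U\cap W}z$ and $(\pi_Uz,\pi_Wz)$ determine each other linearly, and $B_n(W)=o(n)$, we get
\begin{equation}\label{eq:cap}
\dim_U\mu=\dim_{U\cap W}\mu\qquad\text{for all }U\subset\R^d.
\end{equation}
From now on we take $E=W$. For $U\subset W$, write $\beta(U)=h-\dim_U\mu=\lim B_n(U)/n$.

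\subsection{Non-concentration property}

\begin{lemma}\label{lem:ncp}
Almost surely, $\nu$ gives zero mass to every proper real algebraic subset of $W$.
\end{lemma}

\begin{proof}
Let $l$ be minimal such that, on a non-null event, $\nu$ charges an embedded $C^1$ submanifold $S$ of dimension $l$. It suffices to show that $l=m$. Put
\[
f(y,z)=\inf_{\dim T=l}\int d(z'-z,T)\,d\nu(z'),
\]
where $T$ ranges over subspaces of $W$. For $\nu$-almost every $z\in S$, the relative mass of $S$ in the dyadic cubes around $z$ tends to $1$. Since $S$ has a tangent space at $z$, we get $f(y_n,z_n)\to0$ with positive probability. By ergodicity, $f=0$ almost surely.

Thus $\nu$ is carried by an affine $l$-plane, which is unique by the minimality of $l$. As $\nu_1$ is a rescaled restriction of $\nu$, the direction $W'$ of this plane is invariant, hence constant. Then $\beta(W')=0$, so $W'=W$ by the choice of $W$.
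\end{proof}

\subsection{Asymptotic independence}
Let $y\mapsto g(y)\in G$ be any measurable choice of lifts. Then $\tilde x=g(y)n_z$ is a lift of $x$. Put $e=\tilde x^+=g(y)(z)\in\mathbb S^d$.

\begin{lemma}\label{lem:indep}
We have $I([e]_n;y)=o(n)$.
\end{lemma}

\begin{proof}
By (E1), $H([e]_n|y)\ge H([z]_n|y)-o(n)=hn-o(n)$. It remains to show that $H([e]_n)\le hn+o(n)$.

Take a ball $B\subset G$ which injects into $\Gamma\backslash G$, with image of positive measure. For a point of the image with lift $b\in B$, let $\tau$ be its first return time under $a$, and define $\gamma\in\Gamma$ by $ba^\tau\in\gamma B$. Let $\mathcal P$ consist of the level sets of $(\tau,\gamma)$ and the complement of the image. Given $\tau$, there are $O(2^{d\tau})$ choices of $\gamma$, and $\tau$ is integrable by Kac's lemma. So $H(\mathcal P)<\infty$, and the $\mathcal P$-name of $x$ up to time $n$ has entropy at most $hn+o(n)$.

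Let $j\ge0$ be the first time with $\tilde xa^j\in\gamma_0B$ for some $\gamma_0\in\Gamma$. If $j\le n$, then $\gamma_0$ and this name determine $n'>n$ and $\gamma'\in\Gamma$ with $\tilde xa^{n'}\in\gamma'B$. For $\tilde x$ in a compact set, this determines $e$ up to $O(2^{-n})$. Apply (E1).
\end{proof}

\section{The carrying submanifold}\label{sec:carrier}

\begin{proposition}\label{prop:carrier}
There exists $g\in G$ such that $\mu(\Gamma\backslash\Gamma gG_W)=1$.
\end{proposition}

We need a general lemma. Its slowly varying weights are in the spirit of Patterson's construction of conformal densities.

\begin{lemma}\label{lem:dir}
Let $\omega$ be a finite non-atomic measure on a smooth manifold $Y$, with lower local dimension zero almost everywhere. Let $\Gamma$ be a countable group of diffeomorphisms preserving the class of $\omega$. Then there is a measurable family of probability measures $\kappa_p$ on the projective spaces $\mathbb P(T_pY)$ such that $\kappa_{\gamma p}=(d\gamma)_*\kappa_p$ for all $\gamma\in\Gamma$ and almost all $p$.
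\end{lemma}

\begin{proof}
Embed $Y$ in $\R^N$. For $s,r>0$, let $\lambda_p^{s,r}$ be the probability measure proportional to $\max\{|q-p|,r\}^{-s}\,d\omega(q)$. The normalizing constant is monotone in $r$ and is at least $r^{-s}\omega(B(p,r))$. So it tends to infinity as $r\to0$, and $\lambda_p^{s,r}$ concentrates at $p$.

Push $\lambda^{s,r}_p$ forward by $q\mapsto\R(q-p)\in\mathbb P(\R^N)$. Along a sequence $r\to0$, take a weak-$*$ limit $(\kappa_p^s)_p$ in the dual of $L^1(\omega,C(\mathbb P(\R^N)))$. Then $\kappa^s_p$ is a probability measure on $\mathbb P(T_pY)$.

Fix $\gamma$ and write $\gamma^{-1}_*\omega=f\omega$ with $f>0$. The measure $\gamma^{-1}_*\lambda^{s,r}_{\gamma p}$ is proportional to
\[
\max\{|\gamma q-\gamma p|,r\}^{-s}f(q)\,d\omega(q).
\]
Near $p$, the first factor is within a factor $C^{s}$ of $\max\{|q-p|,r\}^{-s}$, where $C=C(\gamma,p)$. The latter weight is a superposition of indicators of balls centered at $p$. So Besicovitch's differentiation theorem gives $\int|f-f(p)|\,d\lambda_p^{s,r}\to0$ for almost all $p$. Hence
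\[
C^{-2s}(d\gamma)_*\kappa_p^s\le\kappa^s_{\gamma p}\le C^{2s}(d\gamma)_*\kappa^s_p.
\]
A second weak-$*$ limit, along $s\to0$, gives $\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:carrier}]
We may assume $m<d$. View the space $Y=G/G_W$ of $m$-spheres as an open subset of the Grassmannian of $(m+2)$-planes in $\R^{d+1,1}$. The sphere $\Sigma=\tilde x(W\cup\{\infty\})=g(y)(W\cup\{\infty\})$ is a function of $y$.

\emph{Step 1: the law of $\Sigma$ has dimension zero.} Let $e^1,\dots,e^{m+2}$ be conditionally independent copies of $e$ given $y$. By Lemma~\ref{lem:ncp}, they almost surely span $\Sigma$. By (E1), conditional independence, and Lemma~\ref{lem:indep},
\begin{equation}\label{eq:zero}
H([\Sigma]_n)\le I\bigl(y;([e^i]_n)_i\bigr)+o(n)\le(m+2)I(y;[e]_n)+o(n)=o(n).
\end{equation}
By Fatou's lemma, the law of $\Sigma$ has lower local dimension zero almost everywhere. So does a convex combination $\omega$, with positive weights, of all its $\Gamma$-translates. If $\omega$ has an atom, then some orbit $\Gamma\backslash\Gamma gG_W$ has positive measure, and we conclude by ergodicity. Suppose it has none, and let $\kappa$ be given by Lemma~\ref{lem:dir}.

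\emph{Step 2: unstable recurrence.} Let $\widehat W=W\oplus\R^{1,1}$. A lift of $x$ identifies the tangent space of $Y$ at its sphere with $\widehat W\otimes W^\perp$. We obtain measures $\kappa(x)$ on $\mathbb P(\widehat W\otimes W^\perp)$, defined on a conull $G_W$-invariant set, with $\kappa(xl)=l^{-1}\kappa(x)$ for $l\in G_W$. Since $a$ is diagonalizable with positive eigenvalues, $a^{-n}\kappa(x)$ converges to an $a$-invariant measure. By Poincar\'e recurrence and ergodicity, $\kappa(x)$ is almost surely a constant $\kappa_0$.

Let $z'$ be a conditionally independent copy of $z$ given $y$. Then $xn_{z'-z}$ has law $\mu$, so $\kappa_0$ is almost surely invariant under $n_{z'-z}$. These vectors $z'-z$ span $W$ by Lemma~\ref{lem:ncp}. A probability measure on a projective space which is invariant under a unipotent map is carried by its fixed points. Hence $\kappa_0$ is carried by $\mathbb P(v_\infty\otimes W^\perp)$, where $v_\infty$ is a null vector representing $\infty$.

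\emph{Step 3: stable recurrence.} Let $w$ be uniform in $Q_{\R^d}$, independent of everything else, and put $\bar y=x\bar n_{-w}$. The lift $g(\bar y)\bar n_w$ of $x$ differs from $\tilde x$ by a random element of $\Gamma$. So its sphere $\Sigma'$ also satisfies \eqref{eq:zero}, by (E1). The sphere $g(\bar y)^{-1}\Sigma'=\iota((w+W)\cup\{\infty\})$ determines $\pi_Ww$ in a Lipschitz manner. Therefore $H([\pi_Ww]_n|\bar y)=o(n)$.

By Lemma~\ref{lem:cons} for $a^{-1}$ and the stable subgroup, the dimension of $\mu$ along $\{\bar n_u:u\in W\}$ is $h>0$. Resampling as in Step 2, we find $u\in W-\{0\}$ such that $\kappa_0$ is invariant under $\bar n_u$. But $\bar n_u$ does not fix $\infty$, which contradicts Step 2.
\end{proof}

\section{Transverse saturation}\label{sec:sat}

Conjugating $\Gamma$, we assume that $\mu(\Gamma\backslash\Gamma G_W)=1$, and we choose the lifts $g(y)$ in $G_W$. Put $g_n=g(y_n)$.

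\begin{lemma}\label{lem:sep}
We have $h\le\delta_{W\cup\{\infty\}}$ and $H([z]_n\,|\,y,[g_n^-]_n)=o(n)$.
\end{lemma}

\begin{proof}
With $p=2^{-n}[z]_n$, we have $g_0n_pa^n=\gamma g_n$ for some $\gamma\in\Gamma\cap G_W$. Suppose that $g_0$ and $g_n$ lie in a fixed compact set. Then $(p,2^{-n})$ is within bounded distance of $g_0^{-1}\gamma o$, so $(y,\gamma)$ confines $[z]_n$ to $O(1)$ values. Since $d(o,\gamma o)\le n\ln2+O(1)$ and $H([z]_n|y)=hn$, the first claim follows on enlarging the compact set.

Next, $\gamma^{-1}o$ is within bounded distance of $g_na^{-n}o$, the point at distance $n\ln2$ from $g_no$ in the direction of $g_n^-$. So $[g_n^-]_n$ confines $\gamma$ to $O(1)$ values. Apply (E1).
\end{proof}

The main result of this section is the following.

\begin{proposition}\label{prop:sat}
Let $U\subsetneq W$ with $\dim_U\mu>0$. Then there is a line $\ell\subset W$ orthogonal to $U$ such that $\dim_{U+\ell}\mu=\dim_U\mu+1$.
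\end{proposition}

\begin{proof}[Proof that Proposition~\ref{prop:sat} implies Theorem~\ref{thm:main}]
Part (1) is Proposition~\ref{prop:carrier} and Lemma~\ref{lem:sep}. For (2), we may assume $U\subset W$ by \eqref{eq:cap}. If $\dim_U\mu>0$, then iterating Proposition~\ref{prop:sat} gives $h=\dim_U\mu+\dim(W/U)$. If $\dim_U\mu=0$, then $h=\beta(U)\le\dim(W/U)$.
\end{proof}

Fix $U$ as in the proposition and a basis adapted to the orthogonal splitting $W=U\oplus V$. Write $\pi=\pi_U$, $B_n=B_n(U)$, and $b=\beta(U)$. We always have $\beta(U+\ell)\ge b-1$. For the sake of contradiction, assume that
\begin{equation}\label{eq:contra}
\beta(U+\ell)>b-1\qquad\text{for all lines }\ell\subset V.
\end{equation}

\subsection{Two entropy estimates}

\begin{lemma}\label{lem:lower}
There exists $\eta>0$ such that, with probability tending to $1$ as $M\to\infty$,
\[
H_M(\pi\nu)\ge(b-o(1))M,\qquad H_M(\pi_{U+\ell}\nu)\ge(b-1+\eta)M\quad\text{for all lines }\ell\subset V.
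\]
\end{lemma}

\begin{proof}
Let $q\ge1$, and let $U',U''$ be subspaces with $\|\pi_{U''}-\pi_{U'}\|\le2^{-q}$. Conditioning on $[z]_i$ gives
\[
H_{i+q}(\pi_{U''}\nu)-H_i(\pi_{U''}\nu)\ge\E[H_q(\pi_{U'}\nu_i)|y]-O(1).
\]
Summing over $i<M$, we obtain
\[
\frac{H_M(\pi_{U''}\nu)}M\ge\E\Bigl[\frac1{qM}\sum_{i<M}H_q(\pi_{U'}\nu_i)\Bigm|y\Bigr]-O\Bigl(\frac1q+\frac qM\Bigr).
\]
By the ergodic theorem, the conditional expectation converges in $L^1$ to $B_q(U')/q$, which tends to $\beta(U')$ as $q\to\infty$. This gives the first bound. By \eqref{eq:contra}, it also gives the second bound on a neighborhood of each line, and the space of lines is compact.
\end{proof}

Given $j\ge M$, a bounded random vector $Z\in V$ with law $\theta$, and a line $\ell\subset V$, put
\[
\Phi(\theta)=H([Z]_j\,|\,[Z]_{j-M}),\qquad\Phi_\ell(\theta)=H([\pi_{U+\ell}Z]_j\,|\,[Z]_{j-M}).
\]

\begin{lemma}\label{lem:inv}
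Let $D\in V$ with $R^{-1}2^{-j}\le|D|\le R2^{-j}$, and $\ell=\R D$. Suppose that $\theta$ and its translate by $D$ have a coupling in which the two points are within $2^{-j-M}$ of each other off an event of probability $p$. Then
\[
\Phi(\theta)\ge\Phi_\ell(\theta)+M-O_R(1+2^MMp).
\]
\end{lemma}

\begin{proof}
Let $T$ be uniform in $\{1,\dots,2^M\}$, independent of $Z$, and let $\theta^+$ be the law of $Z^+=Z+TD$. Iterating the coupling, we couple $\theta^+$ to $\theta$ within distance $2^{-j}$ off an event of probability $2^Mp$. Conditioning on this event gives $|\Phi(\theta^+)-\Phi(\theta)|=O(1+2^MMp)$. Since $|Z^+-Z|\le R2^{M-j}$ and $\pi_{U+\ell}Z^+=\pi_{U+\ell}Z$, we have
\[
\Phi(\theta^+)\ge H([Z^+]_j\,|\,[Z]_{j-M})-O_R(1)\ge\Phi_\ell(\theta)+H([Z^+]_j\,|\,Z)-O_R(1).
\]
The last entropy is $M-O_R(1)$.
\end{proof}

\subsection{Nonlinear projections}
Let $\mathcal M$ be the M\"obius group of $W\cup\{\infty\}$. Let $K_U<\mathcal M$ be the group of Euclidean isometries of $U$, acting trivially on $V$. For $g\in G_W$, let $\bar g$ be its image in the manifold $\mathcal M/K_U$. Both $g^-$ and
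\[
\varphi(\bar g,e)=\pi(g^{-1}e),\qquad e\ne g^-,
\]
depend only on $\bar g$, and they are smooth. An element of the Lie algebra of $\mathcal M$ is a vector field
\[
\xi(z)=v+tz+Sz+|z|^2w-2\langle w,z\rangle z,
\]
with $v,w\in W$, $t\in\R$, and $S$ antisymmetric. We claim that
\begin{equation}\label{eq:kernel}
\pi\xi\equiv0\quad\Longrightarrow\quad\xi\in\operatorname{Lie}(K_U).
\end{equation}
Indeed, evaluating the quadratic part at $z\in U-\{0\}$ gives $\pi w=0$. Then $\langle w,z\rangle\pi z\equiv0$, so $w=0$ as $V\neq0$. Pairing the linear part with $z\in V$ gives $t=0$. Hence $\pi S=0$ and $\pi v=0$.

\subsection{Proof of Proposition~\ref{prop:sat}}
We fix a large integer $M$ and let $n\to\infty$. The constants $M_0,c_0,R$ below are independent of $M$ and $n$. Put
\begin{gather*}
g=g_n,\qquad e=g(z_n),\qquad Z=\pi z_n=\varphi(\bar g,e),\qquad c=[e]_{2M},\\
\cA=\sigma(y,[\pi z]_n),\qquad\cB_j=\sigma(\cA,[\bar g]_j)\subset\cF_n.
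\end{gather*}

\emph{Step 1: choice of a scale.} By Lemmas~\ref{lem:indep} and~\ref{lem:cons},
\begin{align*}
I([e]_{2n};\cF_n|\cA)&\le I([e]_{2n};y_n)=o(n),\\
I([Z]_{2n},c\,;\cF_n|\cA)&\le(B_{3n}-B_n)-B_{2n}+O(M)=o(n).
\end{align*}
Write $X=[\bar g]_{j+2M}$. By (E3), for all but $o(n)$ indices $M\le j<n$, the three quantities
\begin{equation}\label{eq:small}
I([e]_{2n};X|\cB_j),\qquad I([Z]_{2n},c\,;X|\cB_j),\qquad I(c\,;\cF_{n+j}|\cF_{n+j-M})
\end{equation}
are uniformly $o(1)$.

On the other hand, $H([z]_n|\cA)=hn-B_n=n\dim_U\mu+o(n)$. By Lemma~\ref{lem:sep} and (E1), $H([\bar g]_n|\cA)\ge n\dim_U\mu-o(n)$. Also $H([\bar g]_{M_0}|\cA)=o(n)$ for fixed $M_0$, by (E1). Therefore
\begin{equation}\label{eq:spread}
\sum_{j<n}H([\bar g]_{j+M_0}|\cB_j)\ge M_0n\dim_U\mu-o(n),
\end{equation}
and each summand is $O(M_0)$.

Let $\bar g^\circ$ be a copy of $\bar g$ which is conditionally independent of everything else given $\cB_j$. If the event
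\begin{equation}\label{eq:apart}
|\bar g-\bar g^\circ|\ge2^{-j-M_0}
\end{equation}
has probability less than $c_0$, then conditioning on $\bar g^\circ$ shows that the $j$-th summand in \eqref{eq:spread} is $O(1+c_0M_0)$. Fix $M_0$ large and $c_0>0$ small so that this is less than $\frac12M_0\dim_U\mu$. Then \eqref{eq:apart} has probability at least $c_0$ for a positive proportion of the indices $j<n$. Choose such an index $j=j(n)\to\infty$ for which the quantities \eqref{eq:small} tend to $0$.

\emph{Step 2: a nontrivial displacement.} Fix a compact set containing $g$ with probability at least $1-c_0/4$. Call a value of $([\bar g]_j,c)$ \emph{good} if it can occur with $g$ in this set. For $M$ and $n$ large, the cells with good values lie in a fixed compact part of the domain of $\varphi$. So the derivatives of $\varphi$ are uniformly bounded on them.

Let $X',X''$ be copies of $X$ which are conditionally independent of each other, and of everything else, given $(\cB_j,c)$. Choosing a representative point in each cell, define
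\[
D=\varphi(\bar g_{X''},e_c)-\varphi(\bar g_{X'},e_c)
\]
for good values. Let $\Omega$ be the event that $([\bar g]_j,c)$ is good and $R^{-1}2^{-j}\le|D|\le R2^{-j}$. We claim that $\mathbb P(\Omega)\ge c_0/3$ for a suitable $R$.

By \eqref{eq:small}, $I(c;X|\cB_j)\to0$. So by (E2), we may replace $(X',X'')$ by $(X,[\bar g^\circ]_{j+2M})$ at the cost of $o(1)$ in probability. For $g$ in the compact set, write $\bar g^\circ=g\exp(\xi)K_U$, where $\xi$ lies in a fixed complement of $\operatorname{Lie}(K_U)$ and $|\xi|\asymp|\bar g-\bar g^\circ|\ll2^{-j}$. Then
\[
D=-\pi\xi(z_n)+O(2^{-2j}+2^{-j-2M}).
\]
By \eqref{eq:kernel}, $\pi\xi$ is a polynomial map of degree at most $2$ with norm comparable to $|\xi|$. Given $(\cF_n,\bar g^\circ)$, the point $z_n$ has law $\nu_n$. By Lemma~\ref{lem:ncp} and compactness, $\sup_P\nu\{|P|\le t\}\to0$ almost surely as $t\to0$, where $P$ ranges over such maps of norm $1$. Fix $t>0$ so that this supremum has mean at most $c_0/4$. With probability at least $c_0/2$, the element $g$ lies in the compact set, \eqref{eq:apart} holds, and $|\pi\xi(z_n)|\gg t2^{-j-M_0}$. For $M$ and $n$ large, the claim follows.

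\emph{Step 3: almost invariance.} Let $\theta$ be the law of $Z$ given $(\cB_j,c)$. Let $\theta'$ and $\theta''$ be its laws given, in addition, that $X$ takes the value $X'$ or $X''$, respectively. All errors $o(1)$ in this step are in the mean.

By the second quantity in \eqref{eq:small} and (E2), both $\theta'$ and $\theta''$ can be coupled to $\theta$ within distance $O(2^{-2n})$, off an event of probability $o(1)$. By the first quantity, the two corresponding conditional laws of $e$ can be coupled to each other in the same way. Extend this coupling to pairs $(\bar g',e')$ and $(\bar g'',e'')$. The points $e',e''$ lie within $O(2^{-2M})$ of $e_c$, and $|\bar g'-\bar g''|\ll2^{-j}$. On $\Omega$, the bounds on the derivatives of $\varphi$ therefore give
\[
\varphi(\bar g'',e'')-\varphi(\bar g',e')=D+O(2^{-j-2M}+2^{-2n})
\]
whenever the coupling succeeds. Composing the three couplings, we see that on $\Omega$ the hypothesis of Lemma~\ref{lem:inv} holds with $p=o(1)$.

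\emph{Step 4: too much entropy.} Let $\cC=\sigma(\cB_j,c,X',X'')$ and $i=j-M$. The event $\Omega$ and the line $\ell=\R D$ are $\cC$-measurable, and $\theta$ is the law of $Z$ given $\cC$. By the third quantity in \eqref{eq:small} and (E2), the law of $[z_{n+i}]_M$ given $(\cF_{n+i},\cC)$ is asymptotic in total variation to its law under $\nu_{n+i}$. Since $[Z]_i$ is $\cF_{n+i}$-measurable, conditioning further on $\cF_{n+i}$ gives
\[
\Phi(\theta)\ge\E[H_M(\pi\nu_{n+i})|\cC]-o(1),\qquad
\Phi_\ell(\theta)\ge\E[H_M(\pi_{U+\ell}\nu_{n+i})|\cC]-O(1)-o(1),
\]
again with errors in the mean. Off $\Omega$, use the first bound. On $\Omega$, use Lemma~\ref{lem:inv} and the second bound. As $\nu_{n+i}$ is distributed like $\nu$, Lemma~\ref{lem:lower} yields
\[
\liminf_{n\to\infty}\E\Phi(\theta)\ge\Bigl(b+\frac{c_0\eta}3-o_{M\to\infty}(1)\Bigr)M.
\]
However, by the monotonicity in Lemma~\ref{lem:cons},
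\[
\E\Phi(\theta)\le H([Z]_j\,|\,[Z]_i,\cA)=B_{n+j}-B_{n+i}\le bM.
\]
For large $M$ this is a contradiction, so \eqref{eq:contra} is false. \qed

\section{Spherical slices of the limit set}\label{sec:slices}

Let $\Gamma$ be non-elementary and geometrically finite. Fix $U$ with $\dim U=k$, and write $\alpha=\alpha_k$ and $F_q=F_q^U$. Theorem~\ref{thm:main} for $a$-ergodic measures and Subsection~\ref{subsec:leaf} give
\begin{equation}\label{eq:var}
F_q(\mu)\le q\alpha\qquad\text{for all $a$-invariant probability measures }\mu.
\end{equation}

Let $\cN_R\subset\Gamma\backslash G$ be the set of frames based within distance $R$ of the convex core, and put $\hgt(x)=d(xo,\Gamma o)/\ln2$. Recall the structure of cusps \cite{Bow}. Outside a compact set, $\cN_R$ lies over a family of disjoint horoballs. Normalize a horoball of rank $r$ to be $\{(p,t):t>1\}$. Its intersection with the convex hull of $\Lambda$ is then within bounded distance of a vertical $(r+1)$-plane, on whose boundary a finite index subgroup of the stabilizer acts by a lattice of translations. There, $\hgt=\log t+O_R(1)$.

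Let $\varkappa$ be the minimum of $k$ and the largest rank of a cusp, with $\varkappa=0$ if there are no cusps. A sublattice of rank $\varkappa$ preserves a $\varkappa$-sphere and has critical exponent $\varkappa/2$. Hence $\varkappa/2\le\alpha$.

\begin{lemma}\label{lem:cusp}
Let $R>0$, $q\ge2$, and $\Delta(x)=\hgt(xa^q)-\hgt(x)$. For $T$ large in terms of $q$ and $R$, every probability measure $\lambda$ on $\{x\in\cN_R:xa^q\in\cN_R,\ \hgt(x)>T\}$ satisfies
\[
F_q(\lambda)\le\frac\varkappa2\int(q-\Delta)\,d\lambda+O_R(\log q).
\]
\end{lemma}

\begin{proof}
Since $\lfloor\Delta\rfloor$ takes $O(q)$ values, it suffices to show that $(y,\lfloor\Delta\rfloor)$ confines $[z]_q$ to $O(2^{\varkappa(q-\Delta)/2})$ values. Fix a lift of $y$. The relevant segments lie in a single horoball, of rank $r$ say.

In the chart of $y$, let $p$ be the base point of this horoball. If $p=\infty$ or $|p|$ is large, then $\Delta=-q+O(1)$. Otherwise $2^\Delta\asymp2^{-q}/(|z-p|^2+4^{-q})$, so $|z-p|\ll2^{-(q+\Delta)/2}$. In both cases there are $O(2^{k(q-\Delta)/2})$ values.

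In the chart of the cusp, let $t$ be the Euclidean height of $yo$. The points $yn_za^qo$ have height comparable to $2^\Delta t$, and lie at horizontal distance $O(2^{(q+\Delta)/2}t)$ from $yo$. As they are within bounded distance of the vertical $(r+1)$-plane, they are covered by $O(2^{r(q-\Delta)/2})$ unit balls. Each ball accounts for $O(1)$ values.
\end{proof}

\begin{proposition}\label{prop:count}
Let $R,\epsilon>0$. If $x\in\cN_R$ and $S\subset Q_U$ is a $2^{-n}$-separated set with $xn_ua^n\in\cN_R$ for all $u\in S$, then
\[
\log\#S\le(\alpha+\epsilon)n+\frac\varkappa2\hgt(x)+O_{R,\epsilon}(1).
\]
\end{proposition}

\begin{proof}
Otherwise there are $x_n$ and $S_n$, along a sequence $n\to\infty$, with $\log\#S_n\ge(\alpha+\epsilon)n+\frac\varkappa2\hgt(x_n)$. In particular $\hgt(x_n)=O(n)$. Let $u$ be uniform in $S_n$, and let $\lambda_n$ be the law of $x_nn_u$. Since $I(u;u-z)=O(1)$,
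\[
F_n(\lambda_n)\ge H([z]_n|u-z)\ge\log\#S_n-O(1).
\]
Fix a large $q$, and let $\rho_n$ be the average of $\lambda_na^j$ over $0\le j\le n-q$. By \eqref{eq:chain} and concavity,
\begin{equation}\label{eq:Sn}
\log\#S_n\le\frac nqF_q(\rho_n)+O(q).
\end{equation}
By convexity of the hull, $\rho_n$ and $\rho_na^q$ are carried by $\cN_{R'}$ for some $R'=R'(R)$. Pass to a vague limit $\rho$. It is $a$-invariant, of mass $p\le1$.

Choose $T$ large so that $\rho\{\hgt\ge T-q\}\le1/q$ and $\rho\{\hgt=T\}=0$. Split $\rho_n$ according to whether $\hgt\le T$. By upper semicontinuity, concavity, and \eqref{eq:var}, the lower part contributes at most $pq\alpha+o(1)$ to $F_q(\rho_n)$. The upper part has mass at most $1-p+1/q+o(1)$.

Put $f=\max\{0,\hgt-T\}$. The functions $\Delta\cdot\mathbf 1_{\hgt>T}$ and $f(\cdot\,a^q)-f$ are bounded by $q$, and they agree when $|\hgt-T|>q$. Telescoping gives
\[
-\int_{\hgt>T}\Delta\,d\rho_n\le\frac qn\hgt(x_n)+2+o(1).
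\]
So Lemma~\ref{lem:cusp} yields
\[
\frac{F_q(\rho_n)}q\le p\alpha+(1-p)\frac\varkappa2+\frac\varkappa2\cdot\frac{\hgt(x_n)}n+O\Bigl(\frac{\log q}q\Bigr)+o(1).
\]
As $\varkappa/2\le\alpha$, this contradicts \eqref{eq:Sn} for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slices}]
Let $o'$ be the point nearest to $o$ on the plane bounded by $C$, and put $t=d(o,o')$. Then $C$ has diameter comparable to $e^{-t}$, and we may assume $r<e^{-t}$. Cover $C$ by $O(1)$ sets $g(Q_U)$, with $go=o'$ and $g(U\cup\{\infty\})=C$. Each such $g$ scales distances in $Q_U$ by a factor comparable to $e^{-t}$. Choose $n$ with $2^{-n}\asymp re^t$.

If $g(u)$ is within $r$ of a limit point, then $o'$ and $gn_ua^no$ are within bounded distance of the ray from $o$ to that point. Also $\hgt(\Gamma g)\le t/\ln2$. By Proposition~\ref{prop:count}, the number of balls needed is
\[
\ll(re^t)^{-\alpha-\epsilon}e^{t\varkappa/2}\le r^{-\alpha-\epsilon}.
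\]

For optimality, let $\Sigma$ be an $l$-sphere with $\delta_\Sigma>0$. Along a sequence $r\to0$, its stabilizer has at least $r^{-\delta_\Sigma+\epsilon}$ orbit points at distance $\ln(1/r)+O(1)$ from $o$. Their shadows have bounded overlap, and lie within $O(r)$ of both $\Sigma$ and $\Lambda$. The $O(r)$-neighborhood of $\Sigma$ is covered by $O(r^{-\max\{0,l-k\}})$ $r$-neighborhoods of $k$-spheres. The pigeonhole principle proves optimality.

If $\Gamma$ is convex cocompact, this stabilizer is non-elementary, so $\dim_{\mathrm H}(\Lambda\cap\Sigma)\ge\delta_\Sigma$ \cite{BJ}. If $l\le k$, take $C\supset\Sigma$. If $l>k$ and $\delta_\Sigma>l-k$, the slicing theorem \cite[Chapter 10]{Mat} gives $k$-spheres $C\subset\Sigma$ with $\dim_{\mathrm H}(\Lambda\cap C)\ge\delta_\Sigma-(l-k)-\epsilon$.
\end{proof}

\section{The rate of mixing of the frame flow}\label{sec:gap}

Let $\Gamma$ be as in Theorem~\ref{thm:gap}. We use the following known results.
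\begin{enumerate}
\item[(R1)] \cite{Hir} Every non-tempered irreducible unitary representation of $G$ is a Langlands quotient $J(\upsilon,s)$, where $\upsilon$ is an irreducible representation of $\SO(d)$ and $d/2<s\le d$. If $s>d-2$, then $\upsilon$ is the representation $\upsilon_k$ on harmonic polynomials of some degree $k$. If $k\ge1$, then $s\le d-1$. The representation $J(\upsilon_k,s)$ contains the $\SO(d+1)$-type $\tau_k$ of harmonic polynomials of degree $k$, and its Casimir eigenvalue is $s(s-d)+k(k+d-2)$.
\item[(R2)] \cite{BO} The non-tempered part of $L^2(\Gamma\backslash G)$ is a direct sum of such representations, with finitely many summands for each $\upsilon$.
\item[(R3)] \cite[Theorem 2.1]{Sha}, \cite[Section 3]{MO2} If a unitary representation weakly contains no $J(\upsilon,s)$ with $s>s_0$, where $s_0>d/2$, then the matrix coefficients of its smooth vectors are $O_\epsilon(e^{-(d-s_0-\epsilon)t})$ times a product of Sobolev norms.
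\end{enumerate}

Put $q=d-2$. We may assume $\alpha_q<q$, since otherwise $s_*\ge d-1$ and (R1)--(R3) already give the theorem. Fix $\sigma$ with $\max\{\alpha_q,q/2\}<\sigma<q$. By (R1)--(R3), Theorem~\ref{thm:gap} follows from the next proposition.

\begin{proposition}\label{prop:gap}
If $J(\upsilon_k,s_k)\subset L^2(\Gamma\backslash G)$ along a sequence $k\to\infty$, then $\limsup s_k\le1+\sigma$.
\end{proposition}

For $u,u'\in\C^{d+1}$, let $P_u$ be the corresponding infinitesimal boost, and let $R_{u,u'}=uu'^{\mathsf T}-u'u^{\mathsf T}$. Then $[P_u,P_{u'}]=R_{u,u'}$, and $[R,P_u]=P_{Ru}$ for infinitesimal rotations $R$. The elements $P_i=P_{e_i}$ for $1\le i\le d-1$ generate a subgroup $L\cong\SO(q+1,1)^\circ$. All sums over $i$ below are over this range. Put $\Delta_L=-\sum_iP_i^2$.

\begin{lemma}\label{lem:super}
For all $0<\lambda<\sigma(q-\sigma)$, there is a smooth function $\phi>0$ on $\Gamma\backslash G$ such that $\Delta_L\phi\ge\lambda\phi$ and the left-invariant derivatives of $\log\phi$ of orders $1$ and $2$ are bounded.
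\end{lemma}

\begin{proof}
Let $f$ be the distance to the convex hull of $\Lambda$. Smoothing $e^{-\sigma f}$ by a radial convolution gives a $\Gamma$-invariant function $w\asymp e^{-\sigma f}$, each of whose derivatives is $O(w)$.

Let $\Pi\subset\HS$ be any $(q+1)$-plane, and let $K_\Pi\subset\Pi$ be the unit neighborhood of the convex set $\{f\le\inf_\Pi f+1\}$. Along a geodesic segment which stays at distance at least $1$ from the hull, $f$ equals its minimum plus the distance to the minimizer, up to a bounded error. Hence
\[
f=\inf\nolimits_\Pi f+d(\cdot,K_\Pi)+O(1)\qquad\text{on }\Pi,
\]
and $K_\Pi$ has bounded diameter if $\inf_\Pi f\ge1$. Otherwise, Proposition~\ref{prop:count} applies with bounded height. In both cases, the part of $K_\Pi$ within distance $t$ of any of its points has volume $O_\epsilon(e^{(\alpha_q+\epsilon)t})$.

The Green function $\mathcal G$ of $\Delta_\Pi-\sigma(q-\sigma)$ is positive, and is comparable to $e^{-\sigma d(p,p')}$ away from the diagonal. Since $\sigma>\alpha_q$ and $K_\Pi$ is convex,
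\[
\psi(p):=\int_{K_\Pi}\mathcal G(p,p')\,dp'\asymp e^{-\sigma d(p,K_\Pi)},
\]
uniformly in $\Pi$. Also $e^{-t\Delta_\Pi}\psi\le e^{-\sigma(q-\sigma)t}\psi$. Consequently $e^{-t\Delta_L}w\ll e^{-\sigma(q-\sigma)t}w$ on $\Gamma\backslash G$.

Put $\phi=\int_0^Te^{\lambda t}e^{-t\Delta_L}w\,dt$. For $T$ large, $(\Delta_L-\lambda)\phi=w-e^{\lambda T}e^{-T\Delta_L}w\ge0$. The heat kernel on $L$ has all exponential moments, uniformly for $t\le T$. So $\phi\asymp w$, and each derivative of $\phi$ is $O(w)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Put $\zeta=(e_d+\sqrt{-1}\,e_{d+1})/\sqrt2$, $\mathsf J=R_{\zeta,\bar\zeta}$, $\mathsf E=P_\zeta$, and $Z_i=R_{\zeta,e_i}$. As operators on $L^2(\Gamma\backslash G)$, they satisfy
\[
[Z_i,Z_i^*]=[\mathsf E^*,\mathsf E]=\mathsf J,\qquad[\mathsf J,\mathsf E]=[Z_i,P_i]=\mathsf E,\qquad[Z_i,\mathsf E]=0.
\]
Write $s=s_k$. Let $v\in J(\upsilon_k,s)$ be a unit highest weight vector of type $\tau_k$, so that $\mathsf Jv=kv$ and $Z_iv=0$. The Casimir eigenvalue of $\tau_k$ is $k(k+d-1)$. So (R1) gives
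\[
\sum_i\|P_iv\|^2+\|\mathsf Ev\|^2+\|\mathsf E^*v\|^2=s(d-s)+k.
\]
Also $\|\mathsf Ev\|^2=k+\|\mathsf E^*v\|^2$. Hence $\sum_i\|P_iv\|^2\le s(d-s)$ and $k\le\|\mathsf Ev\|^2\le k+d^2$.

Define $D_i=P_i-(k+1)^{-1}Z_i^*\mathsf E$. The commutation relations give $\|Z_i^*\mathsf Ev\|^2=(k+1)\|\mathsf Ev\|^2$ and $\langle P_iv,Z_i^*\mathsf Ev\rangle=\|\mathsf Ev\|^2$. Therefore
\begin{equation}\label{eq:energy}
\sum_i\|D_iv\|^2=\sum_i\|P_iv\|^2-\frac{d-1}{k+1}\|\mathsf Ev\|^2\le(s-1)(d-1-s)+O(k^{-1}).
\end{equation}

Let $\phi$ be as in Lemma~\ref{lem:super} and $f_i=P_i\log\phi$. Since $Z_i(f_iv)=(Z_if_i)v$,
\[
2\operatorname{Re}\langle D_iv,f_iv\rangle=-\int(P_if_i)|v|^2+O(k^{-1/2}).
\]
As $\sum_i(P_if_i+f_i^2)=-\Delta_L\phi/\phi\le-\lambda$, we obtain
\[
0\le\sum_i\|D_iv-f_iv\|^2\le\sum_i\|D_iv\|^2-\lambda+O(k^{-1/2}).
\]
Together with \eqref{eq:energy}, this gives $\liminf(s_k-1)(q-(s_k-1))\ge\sigma(q-\sigma)$. Both $s_k-1$ and $\sigma$ exceed $q/2$, and $t\mapsto t(q-t)$ is decreasing for $t\ge q/2$. The proposition follows.
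\end{proof}

\end{document}
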